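\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Rk}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\me}{\mathbf e}
\newcommand{\mj}{\mathbf j}
\newcommand{\mr}{\mathbf p}
\newcommand{\mt}{\mathbf t}

\title[Static clusters at the black hole threshold]{Quantitative stability inequalities and static star clusters at the threshold of black hole formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
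We construct smooth static solutions of the spherically symmetric Einstein--Vlasov system which decrease with the particle energy and lie exactly at the threshold of black hole formation. If $f_0$ is such a solution and $\delta>0$ is arbitrarily small, then $(1+\delta)f_0$ collapses to a black hole which swallows all the matter, while $(1-\delta)f_0$ disperses in a future geodesically complete spacetime. The same alternative holds along every admissible one-parameter family transversal to a fixed hyperplane, after a time of order $\log(1/|\delta|)$. This gives rigorous examples of type I critical collapse, for massive and for massless particles. The solutions are thin shells. Their interior obeys a perturbed gravitational Vlasov--Poisson system, which we control by a quantitative stability inequality.
\end{abstract}

\maketitle

\section{Motivation and main results}

We study the fate of a self-gravitating collisionless equilibrium after a small perturbation. In Newtonian gravity, a spherical steady state which decreases with the particle energy keeps its shape. Lemou, M\'ehats and Rapha\"el proved this under spherical perturbations \cite{LMR1} and, for isotropic states, under general perturbations \cite{LMR2}. Lemou \cite{L} turned the second result into an inequality which bounds the $L^1$ distance to the steady state by conserved quantities.

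In general relativity a different answer is expected. Zel'dovich and Podurets \cite{ZP} predicted that sufficiently compact clusters collapse. Simulations of the Einstein--Vlasov system \cite{RRS,OC,AR,AC} suggest a precise picture, called \emph{type I critical collapse}. An unstable static solution separates the data which form a black hole from those which do not. The mass of the black hole stays away from zero at the threshold, and nearby solutions linger for a time proportional to the logarithm of the inverse distance to the threshold.

On the rigorous side, Had\v zi\'c, Lin and Rein \cite{HLR} found a growing mode of the linearized system at large central redshift. They state the splitting into collapsing and dispersing perturbations as an expectation; see also the review \cite{R}. An instability theorem does not decide this question, since it says nothing once the solution has left a small neighbourhood of the equilibrium. Black holes are known to form from suitable data far from equilibrium \cite{AKR2}, and solutions with small or outgoing data are global \cite{RR,AKR1}. For charged particles, Kehle and Unger \cite{KU} showed that extremal black holes can lie on the threshold. To our knowledge, no regular static solution of the Einstein--Vlasov system has been shown to lie on it.

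Here we establish the type I picture for a family of smooth static shells of small but fixed thickness. Infinitely thin shells obey an ordinary differential equation, due to Israel \cite{I} and, for counter-rotating particles, to Evans \cite{E}. Thin static Vlasov shells were studied in \cite{A,GlR}. The difficulty is to control the interior of a smooth shell during an unbounded number of internal oscillations. We do so with an inequality of the type of \cite{L}, proved by the energy-Casimir method \cite{GuR}. Quantitative stability was used for a similar purpose, in the mean-field limit, by Caglioti and Rousset \cite{CR}. Our treatment of the unstable direction is an ejection argument in the manner of \cite{NS}.

Subsection 1.1 contains the main theorem and subsection 1.2 the stability inequality. In subsection 1.3 we state a criterion for collapse and dispersal and deduce the main theorem from it. The inequality is proved in section 2 and the criterion in section 3.

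\subsection{Definitions and main theorem}

The speed of light and the gravitational constant are equal to $1$. We use metrics of the form
\begin{equation}\label{metric}
g=-N(t,z)^2dt^2+dz^2+r(t,z)^2\,d\Omega^2 .
\end{equation}
Thus $z$ is the proper distance to the centre. The centre will be empty, and $t$ is its proper time. A particle has squared rest mass $\kappa\ge0$, radial momentum $p$ and squared angular momentum $L$. The density $f(t,z,p,L)\geq0$ is $4\pi^2$ times the usual one, so that $f\,dz\,dp\,dL$ counts particles. The Vlasov equation is
\begin{equation}\label{vlasov}
\pa_tf+\pa_pH\,\pa_zf-\pa_zH\,\pa_pf=0,\qquad H=Ne,\qquad e=\sqrt{\kappa+p^2+L/r^2}.
\end{equation}
We introduce the moments
$$(\me,\mj,\mr,\mt)=\iint\Big(e,\ p,\ \frac{p^2}{e},\ \frac{L}{r^2e}\Big)f\,dp\,dL .$$
After division by $4\pi r^2$ these are the energy density, the current, the radial pressure and twice the tangential pressure. At each time the fields are determined by
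\begin{equation}\label{fields}
\begin{gathered}
r'=\Gamma,\qquad \Gamma'=\frac m{r^2}-\frac{\me}r,\qquad U'=\frac{\mj}r,\qquad m'=\Gamma\me+U\mj,\\
N''=N\Big(\frac{\me-\mr+\mt}{r^2}-\frac{2m}{r^3}\Big),
\end{gathered}
\end{equation}
where $'=\pa_z$, with $r=z$, $\Gamma=N=1$ and $U=m=0$ to the left of the support of $f$.

\begin{Prop}\label{prop1}
Let $f_{in}\ge0$ be smooth and compactly supported in $\{z>0,L>0\}$, and assume that \eqref{fields} can be solved across its support with $r,N>0$. Then \eqref{vlasov}--\eqref{fields} has a unique smooth local solution, which depends smoothly on parameters in the data. It can be continued as long as the support stays in a compact subset of $\{z>0,L>0\}$ and $r^{\pm1},N^{\pm1},\Gamma,U,N'$ stay bounded between the two ends of the support. Moreover
\begin{equation}\label{hawking}
U=N^{-1}\pa_tr,\qquad 2m=r(1+U^2-\Gamma^2),
\end{equation}
the pair $(g,f)$ solves the Einstein--Vlasov system, and $m$ equals a constant $M$ to the right of the support.
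\end{Prop}

Our data will satisfy $r>2M>0$ and $\Gamma>0$ just outside the matter. The solution is then completed to an asymptotically flat spacetime of mass $M$ as follows. Choose a causal curve $z=z_+(t)$ in the vacuum to the right of the matter. By Birkhoff's theorem, a neighbourhood of it is isometric to a neighbourhood of a causal curve in the Kruskal spacetime, starting in the right exterior. Continue the initial slice there to spacelike infinity. Then attach to $\{z\le z_+(t)\}$ the region swept out by the outgoing radial light rays issued from the curve and from the continued slice. We call this region the \emph{Kruskal part}. Every past inextendible causal curve meets the initial slice, so the resulting spacetime is contained in the maximal development of the data.

We say that the solution \emph{collapses} if its maximal future development contains a trapped sphere and has a complete future null infinity, and if all the particles enter a black hole of final mass $M$. We say that it \emph{disperses} if this development is future causally geodesically complete, all the particles satisfy $r\ge ct$ for some $c>0$, and the energy density is $O(t^{-2})$.

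We now describe the static solutions. Let
$$\kappa_1=\frac{\sqrt{17}-1}2,\qquad \kappa_2=\frac{3+\sqrt{33}}2 .$$
Throughout the paper $0\le\kappa<\kappa_2$, and we define positive constants by
\begin{equation}\label{constants}
\gamma_*=\sqrt{1+\kappa},\quad n_*=\frac2{\gamma_*(3+\kappa)},\quad M_*=\frac{2(2+\kappa)}{(3+\kappa)^2},\quad \sigma^2=\frac{6+3\kappa-\kappa^2}{(1+\kappa)^2(3+\kappa)}.
\end{equation}
We fix a profile $F\in C^\infty(\RR)$ such that $F=0$ on $[0,\infty)$, $F'<0$ on $(-\infty,0)$, and $F/F'$ is bounded on $(-1,0)$. An example is $F(h)=\exp(1/h)$ for $h<0$. For $\eps>0$, let $\chi(L)$ be any smooth probability density supported in $|L-1|\le\eps^2$.

\begin{Prop}\label{prop2}
There is $\xi_1>0$ such that, for small $\eps$, the system has a smooth static solution $f_0$ whose spatial support is interior to $I_\eps=[1-\eps,1+\xi_1\eps]$ and which satisfies
\begin{equation}\label{ansatz}
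f_0=\eps^{-3/2}F(h_0)\chi(L)\quad\text{for } z\in I_\eps,\qquad h_0=\frac{H_0-\gamma_*}\eps .
\end{equation}
Here $H_0$ is the particle Hamiltonian generated by $f_0$. One has $U=0$ and $\Gamma>0$. As $\eps\to0$, the particle number $n_0$ tends to $n_*$ and the mass $M_0$ tends to $M_*$.
\end{Prop}

\begin{Definition}\label{def1}
An \emph{admissible family} is a family of data $f_\delta$ which is smooth in $(\delta,z,p,L)$ for $\delta$ near $0$, vanishes for $z\notin I_\eps$, and satisfies for some constant $C$
\begin{equation}\label{sandwich}
F(h_0+C|\delta|)\chi\ \le\ \eps^{3/2}f_\delta\ \le\ F(h_0-C|\delta|)\chi\qquad\text{for } z\in I_\eps .
\end{equation}
Its \emph{tangent} is $\dot f=\pa_\delta f_\delta|_{\delta=0}$.
\end{Definition}

The family $(1+\delta)f_0$ is admissible, with $C$ independent of $\eps$, by the assumption on $F/F'$. So is any transport of $f_0$ by a smooth flow in $(z,p)$, for instance a displacement or a radial kick. Admissibility is preserved by averaging two families and by rescaling $\delta$. The tangents therefore form a vector space $\mathcal T$.

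\begin{Thm}[Critical collapse]\label{thm1}
Let $\eps$ be small enough, depending on $\kappa$ and $F$. There is a linear form $\ell$ on $\mathcal T$, with $\ell(f_0)=1$, such that the following holds for every admissible family with $\ell(\dot f)\ne0$ and all sufficiently small $\delta\neq0$.
\begin{itemize}
\item[i)] If $\delta\,\ell(\dot f)>0$, the solution with datum $f_\delta$ collapses. The mass of the black hole tends to $M_0>0$ as $\delta\to0$.
\item[ii)] If $\delta\,\ell(\dot f)<0$ and $\kappa<\kappa_1$, the solution disperses.
\item[iii)] In these two cases, let $T_\delta$ be the first time at which the mean value of $z$ over the particles differs from $1$ by $1/2$. Then, with $C$ depending only on $\kappa$ and $F$,
$$\limsup_{\delta\to0}\Big|\frac{T_\delta}{\log(1/|\delta|)}-\frac1\sigma\Big|\le C\sqrt\eps .$$
\end{itemize}
In particular, if $\kappa<\kappa_1$ and $\delta>0$ is small, then $(1+\delta)f_0$ collapses and $(1-\delta)f_0$ disperses.
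\end{Thm}

\begin{Rk}
Take $\kappa=1$, so that $M_*=3/8$ and $\sigma^2=1/2$. Then \eqref{ansatz} holds on the whole phase space. Indeed, outside the shell $H_0^2|_{p=0}$ is proportional to $(1-2M_0/r)(1+L/r^2)$, which increases with $r$ because $L<12M_0^2$. In the flat interior it decreases with $r$. Thus $f_0$ is a function of energy and angular momentum which decreases with the energy, as in the Newtonian stability theorem of \cite{LMR1}. The value $\kappa=0$ gives massless particles, with $2M_*=8/9$.
\end{Rk}

\begin{Rk}
The thickness $\eps$ is fixed before $\delta$ tends to $0$. The theorem concerns thin shells and spherical perturbations only. It does not cover the isotropic models of \cite{HLR}, and it makes no claim when $\ell(\dot f)=0$.
\end{Rk}

\subsection{A quantitative stability inequality inside the shell}

Let $n$ be the number of particles, and let $Z$ and $P$ be the mean values of $z$ and $p$. Set
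$$\gamma=\sqrt{\kappa+Z^{-2}},\quad \bar e=\sqrt{\gamma^2+P^2},\quad \lambda=\frac\kappa{Z^2}+\frac3{Z^4},\quad \alpha=\Big(\frac{\gamma^2}{\bar e^3\lambda}\Big)^{1/3},\quad\omega=\alpha\lambda .$$
We pass to the comoving variables $(x,v)$ and the comoving density $G$ defined by
\begin{equation}\label{comoving}
z=Z+\eps\alpha x,\qquad p=P+\frac{\sqrt\eps}\alpha\,v,\qquad G(x,v,L)=\eps^{3/2}f(z,p,L).
\end{equation}
Then $\int G=n$ and $\int xG=\int vG=0$. We call $(Z,P,G)$ the \emph{state}, and we put
$$\rho=\iint G\,dv\,dL,\qquad \phi=\tfrac12|x|*\rho .$$
A prime on a function of $x$ denotes $\pa_x$. An index $0$ refers to the static solution and an index $*$ to its limit as $\eps\to0$. All densities are supported in $|L-1|\le\eps^2$.

Let us explain the mechanism. To leading order, $(Z,P)$ follows the flow of the thin shell Hamiltonian
\begin{equation}\label{israel}
\cH(Z,P,n)=\bar e-\frac{n\gamma^2}{2Z}.
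\end{equation}
For $n=n_*$ this flow has a saddle at $(1,0)$ with exponents $\pm\sigma$. One unstable branch enters $Z<2M_*$, and the other goes to infinity if $\kappa<\kappa_1$. Near the saddle we use the coordinates
\begin{equation}\label{upm}
u_\pm=Z-Z_0-\beta(n-n_0)\pm\frac P{\gamma_*\sigma},\qquad s=|u_+|+|u_-|+|n-n_0|,
\end{equation}
where $\beta=(3+\kappa)/(2\gamma_*\sigma^2)$. Meanwhile $G$ follows, again to leading order, the one-dimensional gravitational Vlasov--Poisson system on the time scale $\sqrt\eps$. It acts back on $(Z,P)$ with a force of size $\eps\|G-G_0\|_{L^1}$. Since $\delta\to0$ at fixed $\eps$, we need a bound on $\|G-G_0\|_{L^1}$ which is \emph{linear} in the size of the perturbation. In \cite{L} the defect of equimeasurability appears under a square root. We avoid this loss by adding a Casimir functional to the energy.

We shall see that $h_0$ converges, locally uniformly in $(x,v)$, to
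\begin{equation}\label{hstar}
h_*=\omega_*\Big(\frac{v^2}2+\phi_*(x)\Big)+\text{const},\qquad \rho_*=\int F(h_*)\,dv .
\end{equation}
Fix a square $\BB=[-b,b]^2$ whose interior contains $\{h_*\le3\}$. For small $\eps$ we have $G_0=\chi F(h_0)$ on $\BB$, and $h_0>2$ on $\pa\BB$. Let $h_-=\min h_*-2$ and
$$\Phi(h)=\int_h^\infty F,\qquad \mathcal C(y,L)=\sup_{h_-\le h\le0}\big(-hy-\chi(L)\Phi(h)\big)\quad (y\ge0).$$
For $G$ supported in $\BB$ we define
\begin{align}
\cB&=\int_{\BB\times\RR_+}\big[\mathcal C(G,L)+h_0G+\chi\Phi(h_0)\big]\,dx\,dv\,dL,\label{defB}\\
D^2&=\cB+\frac{\omega_0}2\int(\phi-\phi_0)(\rho-\rho_0)\,dx+C_0(n-n_0)^2 .\label{defD}
\end{align}

\begin{Thm}[Control of the interior of the shell]\label{thm2}
There are $C_0,C,\eta_0>0$, depending only on $\kappa$ and $F$, such that the following holds for small $\eps$. Assume that $G$ is supported in $\BB$, that $s\le\sqrt\eps$ and that $\|G-G_0\|_{L^1}\le\eta_0$.
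\begin{itemize}
\item[i)] One has $\|G-G_0\|_{L^1}^2\le C\cB$ and $C^{-1}\cB\le D^2\le C\cB$.
\item[ii)] Along a solution, as long as these assumptions hold,
\begin{equation}\label{diffineq}
|\dot u_\pm\mp\sigma u_\pm|\le C(\sqrt\eps\,s+\eps D),\qquad \Big|\frac{d}{dt}D^2\Big|\le CD\,(s+\sqrt\eps\,D).
\end{equation}
\end{itemize}
\end{Thm}

The proof is given in subsection \ref{proof2}.

\subsection{Application: a criterion for collapse and dispersal}

\begin{Thm}[The sign of $u_+$ decides]\label{thm3}
Let $K\ge1$, and let $\eps$ be small enough, depending on $\kappa,F,K$. Assume that at $t=0$ the smooth density $G$ is supported in $\BB\cap\{h_0\le1\}$, that $\|G-G_0\|_{L^1}<\eta_0$, and that
\begin{equation}\label{cone}
0<|u_+|<\eps^{3/4},\qquad s+D\le K|u_+| .
\end{equation}
Then $\frac d{dt}\log|u_+|=\sigma+O(\sqrt\eps)$ up to the time $t_1$ at which $|u_+|=\eps^{3/4}$. If $u_+(0)<0$, the solution collapses. If $u_+(0)>0$ and $\kappa<\kappa_1$, it disperses. In both cases $|Z-1|$ first reaches $1/2$ at a time $t_1+O(\log(1/\eps))$.
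\end{Thm}

This theorem is proved in section 3.

\begin{proof}[Proof of Theorem \ref{thm1} using Theorems \ref{thm2} and \ref{thm3}]
Consider an admissible family. By \eqref{sandwich}, at $t=0$ we have $s=O(|\delta|)$ and $G=\chi F(h_0-k)$ for a function $k=O(|\delta|)$. For such a $G$, the integrand in \eqref{defB} equals $kG-\chi\Phi(h_0-k)+\chi\Phi(h_0)$. By the convexity of $\Phi$ this is at most $k(G-G_0)$. Hence
$$s(0)+D(0)\le A|\delta|,$$
where $A$ depends on the family only through the constant in \eqref{sandwich}. Let
$$y(t)=\pa_\delta u_+(t)\big|_{\delta=0}.$$
By Proposition \ref{prop1}, $y$ depends linearly on $\dot f$. Also $|y(0)|\le A$.

For the family $(1+\delta)f_0$ we have $Z=Z_0$, $P=0$ and $u_+=-\beta n_0\delta$ at $t=0$, and $A$ is independent of $\eps$. So \eqref{cone} holds with some $K=K(\kappa,F)$. Since $t_1\to\infty$ as $\delta\to0$, Theorem \ref{thm3} shows that the corresponding function $\bar y$ satisfies
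\begin{equation}\label{ybar}
\bar y(t)\le-\beta n_0\,e^{\sigma t/2}\qquad\text{for all } t\ge0 .
\end{equation}

Return to a general family, and suppose that there is a first time $t_0$ at which $|y(t_0)|=Ae^{\sigma t_0/3}$. We claim that, for small $\delta\ne0$, the assumptions of Theorem \ref{thm3} hold at $t_0$ with some $K=K(\kappa,F)$. On $[0,t_0]$ the solution and its characteristics converge to the static ones as $\delta\to0$. So Theorem \ref{thm2} applies there, and only the second inequality in \eqref{cone} needs a proof. For small $\delta$,
$$|u_+(t)|\le2A|\delta|e^{\sigma t/3}\ \text{ on }[0,t_0],\qquad |u_+(t_0)|\ge\tfrac12A|\delta|e^{\sigma t_0/3}.$$
By \eqref{diffineq}, the quantity $Y=|u_-|+|n-n_0|+\sqrt\eps D$ satisfies $\dot Y\le C\sqrt\eps\,(|u_+|+Y)$. If $C\sqrt\eps\le\sigma/6$, Gronwall's lemma gives $s\le CA|\delta|e^{\sigma t/3}$. The same bound for $D$ then follows from $\dot D\le C(s+\sqrt\eps D)$. These constants depend only on $\kappa$ and $F$, which proves the claim. We fix $K$ accordingly, and then $\eps$. By Theorem \ref{thm3}, $y$ does not vanish after $t_0$.

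For each integer $j$ choose $(a_j,b_j)$ on the unit circle with $a_jy(j)+b_j\bar y(j)=0$. The family $\frac12\big(f_{2a_j\delta}+(1+2b_j\delta)f_0\big)$ is admissible, with a constant $A'$ independent of $j$, and its tangent is $a_j\dot f+b_jf_0$. By the previous paragraph,
$$|a_jy+b_j\bar y|\le A'e^{\sigma t/3}\quad\text{on }[0,j].$$
Let $(a_\infty,b_\infty)$ be a limit point. It satisfies the same bound on $[0,\infty)$, and $a_\infty\neq0$ by \eqref{ybar}. Therefore
$$\ell(\dot f):=\lim_{t\to\infty}y(t)/\bar y(t)$$
exists. This defines a linear form with $\ell(f_0)=1$.

If $\ell(\dot f)\ne0$, then $t_0$ exists by \eqref{ybar}, and $u_+(t_0)$ has the sign of $-\delta\,\ell(\dot f)$. Theorem \ref{thm3} gives i) and ii), since $M$ is continuous in $\delta$. It also gives iii), because $t_0$ is independent of $\delta$ and $u_+(t_0)\sim\delta y(t_0)$.
\end{proof}

\section{Proof of the stability inequality}

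We first prove the two propositions. We then expand the equations in the comoving variables and prove Theorem \ref{thm2}.

\subsection{Proof of Proposition \ref{prop1}}

As long as the bounds in the statement hold, Gronwall's lemma in $z$ shows that $r,\Gamma,U,m,N,N'$, and hence $\nabla H$, are Lipschitz functions of $f\in L^1$ with values in $L^\infty$. The second derivatives of $H$ are bounded in terms of $\|f\|_{L^\infty}$, which is conserved. Those of order $k+2$ are bounded in terms of $\|f\|_{C^k}$. These are the same estimates as for the one-dimensional Vlasov--Poisson system. The usual iteration along characteristics is therefore bounded in every $C^k$ and contracts in $L^1$ for short times. This gives existence, uniqueness, smooth dependence and the continuation criterion.

The difference $\Delta=m-\frac r2(1+U^2-\Gamma^2)$ satisfies $\Delta'=\Gamma\Delta/r$, so it vanishes. Next, set
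$$A_1=\pa_tr-NU,\q A_2=\pa_t\Gamma-N'U-\frac{N\mj}r,\quad A_3=\pa_tU-N'\Gamma+N\Big(\frac m{r^2}+\frac{\mr}r\Big).$$
Then $A_1'=A_2$. The Vlasov equation gives
$$\pa_t\me=-(N\mj)'-N'\mj-\frac{\mt\,\pa_tr}r,\qquad \pa_t\mj=-(N\mr)'-N'\me+\frac{N\Gamma\mt}r .$$
Write $\equiv$ for equality modulo linear combinations of the $A_i$. Differentiating $\Delta=0$ in time gives $\pa_tm\equiv-N(U\mr+\Gamma\mj)$. Using these three identities and \eqref{fields}, we find
$$A_2'\equiv U\Xi,\qquad A_3'\equiv\Gamma\Xi,\qquad \Xi=N\Big(\frac{\me-\mr+\mt}{r^2}-\frac{2m}{r^3}\Big)-N''=0 .$$
The $A_i$ thus solve a linear homogeneous system in $z$. They vanish near the centre, hence everywhere. This proves \eqref{hawking} and the constancy of $M$.

In spherical symmetry the Einstein equations consist of an angular equation and of
$$\nabla_a\nabla_br=\frac m{r^2}g_{ab}-4\pi r\,(T_{ab}-g_{ab}\operatorname{tr}T)$$
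on the $(t,z)$ plane. In the frame $(N^{-1}\pa_t,\pa_z)$, the three components of this equation are $A_3=0$ and the equations for $U'$ and $\Gamma'$. Given these, the angular equation is the one for $N''$. \qed

\subsection{Proof of Proposition \ref{prop2}}

Insert \eqref{ansatz} into \eqref{fields}. The ansatz is even in $p$, so $U=0$. Write
$$z=1+\eps\xi,\qquad r=1+\eps\hat r,\qquad N=1+\eps\hat N,\qquad p=\sqrt\eps\,\hat p .$$
As a function of these variables, $h_0$ converges in $C^1_{loc}$ to $\hat p^2/(2\gamma_*)+\varphi$, where $\varphi=\gamma_*\hat N-\hat r/\gamma_*$. We obtain an ordinary differential system in $\xi$ for $(\hat r,\hat N,\Gamma,N',m)$, with flat data at $\xi=-1$. It converges in $C^1_{loc}$ to
\begin{gather*}
\pa_\xi\hat r=\Gamma,\qquad \pa_\xi\hat N=N',\qquad \pa_\xi\Gamma=-\gamma_*\varrho(\varphi),\\
\pa_\xi N'=\frac{2+\kappa}{\gamma_*}\varrho(\varphi),\qquad \pa_\xi m=\gamma_*\Gamma\varrho(\varphi),
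\end{gather*}
where $\varrho(\varphi)=\int F(\hat p^2/(2\gamma_*)+\varphi)\,d\hat p$. In the limit,
$$\pa_\xi^2\varphi=(3+\kappa)\varrho(\varphi),\qquad \varphi=-\xi/\gamma_*\ \text{ for }\xi\le0 .$$
The energy $\frac12(\pa_\xi\varphi)^2+(3+\kappa)\int_\varphi^0\varrho$ is constant, and its second term tends to $+\infty$ as $\varphi\to-\infty$. Hence $\varphi$ has a minimum at some $\xi_0>0$ and is symmetric about it. For $\xi>2\xi_0$ it is positive, with slope $1/\gamma_*$. It follows that $(3+\kappa)\int\varrho\,d\xi=2/\gamma_*$, that is, $\int\varrho\,d\xi=n_*$. So $\Gamma$ decreases from $1$ to $(1+\kappa)/(3+\kappa)$, and the final value of $m=(1-\Gamma^2)/2$ is $M_*$.

Take $\xi_1=2\xi_0+1$. By continuous dependence, for small $\eps$ the solution exists on $[-1,\xi_1]$, and $h_0>0$ near both ends. We extend $f_0$ by zero. It is smooth and locally a function of $(H_0,L)$, so it solves \eqref{vlasov}. Finally $P_0=0$ and $Z_0=1+\eps\xi_0+o(\eps)$. The change of variables \eqref{comoving} then gives \eqref{hstar}. \qed

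\subsection{The equations in comoving variables}

Set
$$\cE=\int(|x|+v^2)\,G,\qquad Q=1+|x|+v^2+\cE .$$

\begin{Lemma}\label{lem1}
Let $\cK\subset(0,\infty)\times\RR$ be a compact neighbourhood of $(1,0)$. There are $d,w_0,C>0$ such that the following holds for small $\eps$. Assume that $(Z,P)\in\cK$, that $n_*/2\le n\le2n_*$, and that $\eps Q\le w^2\le w_0^2$ on the support of $G$. Then the fields exist for $z\le Z+d$ and obey the bounds required in Proposition \ref{prop1}. The mean values and the characteristics satisfy
\begin{equation}\label{slowfast}
(\dot Z,\dot P)=(\pa_P\cH,-\pa_Z\cH)+S,\qquad (\dot x,\dot v)=\frac\omega{\sqrt\eps}\,(v,-\phi')+R,
\end{equation}
where $\operatorname{div}_{x,v}R=0$. Wherever $\eps Q\le w^2$, we have
\begin{equation}\label{rough}
|S|\le C(1+\cE)(\sqrt\eps|P|+\eps),\quad |R_1|\le C(|P|+w)Q,\quad |R_2|\le C(|P|+w)\sqrt Q .
\end{equation}
If $G$ is supported in $\BB$, then on $\BB$
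\begin{equation}\label{lip}
|S-S_0|\le C\big(\sqrt\eps\,s+\eps\|G-G_0\|_{L^1}\big),\qquad |R-R_0|\le C\big(s+\sqrt\eps\|G-G_0\|_{L^1}\big).
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: bounds on the fields.} Let $\nu(z)$ be the number of particles to the left of $z$. Consider $|z-Z|\le d$, with $w_0^2\ll d\ll1$. As long as $Z/2\le r\le2Z$ and $1/2\le N\le2$, the four moments are bounded by $C\pa_z\nu$. The equations for $(\Gamma-1,U,m)$ are linear, with coefficients $O(1+\pa_z\nu)$ and sources $O(\pa_z\nu)$. Gronwall's lemma and the equation for $N''$ give
\begin{equation}\label{nu}
|\Gamma-1|+|U|+|m|+|N'|\le C\nu,\qquad |r-z|+|N-1|\le C\int_0^z\nu .
\end{equation}
The last term is $O(d)$, so the assumed bounds on $r$ and $N$ persist up to $Z+d$. We also note that
\begin{equation}\label{intnu}
\int_0^z\nu=\eps\alpha\int(x-\tilde x)_+\,\rho(\tilde x)\,d\tilde x\le C\eps Q .
\end{equation}

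\emph{Step 2: expansion of the characteristics.} We write $\cO$ for any function of $(x,v,L)$ and of the state which has the following two properties, uniformly in $\eps$:
\begin{itemize}
\item[--] it is bounded by $CQ$ wherever $\eps Q\le w^2$;
\item[--] for $(x,v)\in\BB$ and $G$ supported in $\BB$, it is a Lipschitz function of $(Z,P,G)\in\cK\times L^1$.
\end{itemize}
The ordinary symbol $O(\cdot)$ denotes a bound only.

Suppose that $G$ is supported in $\BB$, and write \eqref{fields} in the variable $x\in[-b,b]$. Each right hand side is a smooth function of the fields and of $(Z,P)$, plus the integral of another such function against $G\,dv\,dL$. All bounds are uniform in $\eps$. By Gronwall's lemma, $r,\Gamma,U,m,N,N'$ at fixed $x$ are Lipschitz functions of the state. Since $dz=\eps\alpha\,dx$, this fact together with \eqref{nu} and \eqref{intnu} shows that
$$r-Z,\qquad N-1,\qquad \int_0^z\frac m{r^2},\qquad \int_0^z\frac{Nm}{r^3}$$
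are all of the form $\eps\cO$.

Let $\Psi(r,N,p,L)$ be smooth and even in $p$. Then $\pa_p\Psi(Z,1,P,1)=O(|P|)$, and Taylor's formula gives
$$\Psi(r,N,p,L)=\Psi(Z,1,P,1)+\sqrt\eps\,P\,O(\sqrt Q)+\eps\cO .$$
We apply this to $e/r$ and to $N(\kappa+2L/r^2)/(r^2e)$, and integrate \eqref{fields}:
\begin{align*}
\Gamma&=1-\frac{\bar e\,\nu}Z+\sqrt\eps\,P\,O(\sqrt Q)+\eps\cO,\\
N'&=\frac{\kappa+2Z^{-2}}{Z^2\bar e}\,\nu+\sqrt\eps\,P\,O(\sqrt Q)+\eps\cO .
\end{align*}
Since $\eps Q\le1$, expansions of this form can be multiplied. From $\dot p=-N'e+N\Gamma L/(r^3e)$ we obtain
\begin{equation}\label{pdot}
\dot p=\frac1{Z^3\bar e}-\lambda\nu+\sqrt\eps\,P\,O(\sqrt Q)+\eps\cO .
\end{equation}
Next, $N/e=\bar e^{-1}-\bar e^{-3}P(p-P)+\eps\cO$. Multiplying by $p=P+(p-P)$ gives
\begin{equation}\label{zdot}
\dot z=\frac P{\bar e}+\frac{\gamma^2}{\bar e^3}(p-P)+\eps P\,O(Q)+\eps^{3/2}v\,\cO .
\end{equation}

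\emph{Step 3: averaging.} Let $\langle\cdot\rangle$ denote the mean over the particles. Then $\langle v\rangle=0$, $\langle\nu\rangle=n/2$ and $\langle Q\rangle\le C(1+\cE)$. Hence
\begin{align*}
\dot Z&=\frac P{\bar e}+\eps P\,O(1+\cE)+\eps^{3/2}\langle v\cO\rangle,\\
\dot P&=\frac1{Z^3\bar e}-\frac{\lambda n}2+\sqrt\eps\,P\,O(\sqrt{1+\cE})+\eps\langle\cO\rangle .
\end{align*}
The leading terms are $\pa_P\cH$ and $-\pa_Z\cH$. As $\alpha$ is even in $P$, we get
$$\dot\alpha/\alpha=O(|P|)+\eps^{3/2}\langle v\cO\rangle .$$
Subtract the mean equations from \eqref{zdot} and \eqref{pdot}. Since $\nu-n/2=\phi'$ and $\gamma^2/(\bar e^3\alpha^2)=\alpha\lambda=\omega$, we find \eqref{slowfast} with
\begin{align*}
R_1&=P\,O(Q)+\sqrt\eps\,\big(v\cO-\langle v\cO\rangle\big)-\frac{\dot\alpha}\alpha x,\\
R_2&=P\,O(\sqrt Q)+\sqrt\eps\,\big(\cO-\langle\cO\rangle\big)+\frac{\dot\alpha}\alpha v .
\end{align*}
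The bounds \eqref{rough} follow from $\sqrt\eps|v|\le\sqrt{\eps Q}\le w$. For \eqref{lip}, the terms with a factor $P$ vanish at the static solution and are estimated by $|P|\le Cs$. The other terms are estimated by the Lipschitz property of $\cO$. Finally, \eqref{comoving} has a constant Jacobian, so $(\dot x,\dot v)$ is divergence free, and so is $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{proof2}

\emph{Step 1: a dual lower bound for $\cB$.} For $y\ge0$ and $h\ge h_-$ we have $\mathcal C(y,L)+hy\ge-\chi\Phi(h)$. Take $h=h_0-k$, where $k$ is any function with $|k|\le1$. Taylor's formula for $\Phi$ gives
\begin{equation}\label{dual}
\cB\ge\int k\,(G-G_0)-\frac12\int_{\BB\times\RR_+}\chi\,\big(|F'(h_0)|+C|k|\big)k^2 .
\end{equation}
The choice $k=c\|G-G_0\|_{L^1}\operatorname{sign}(G-G_0)$, with $c$ small, gives $\|G-G_0\|_{L^1}^2\le C\cB$. In particular $(n-n_0)^2\le C\cB$.

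\medskip
\emph{Step 2: a Poincar\'e inequality.} Let $W=\omega_*\int|F'(h_*)|\,dv$. Then $\rho_*'=-W\phi_*'$ and $\phi_*''=\rho_*$, and $W$ is positive exactly on the interval where $\rho_*$ is. Let $k\in H^1(-b,b)$ satisfy $\int Wk=0$. By the Cauchy--Schwarz inequality,
\begin{align*}
\Big(\int W\Big)\int Wk^2&=\iint_{x<\tilde x}W(x)W(\tilde x)\big(k(\tilde x)-k(x)\big)^2\\
&\le\iint_{x<\tilde x}W(x)W(\tilde x)\big(\phi_*'(\tilde x)-\phi_*'(x)\big)\int_x^{\tilde x}\frac{k'^2}{\rho_*}\\
&=\Big(\int W\Big)\int_{\rho_*>0}k'^2 .
\end{align*}
The last equality follows from Fubini's theorem and $\int_x^\infty W\phi_*'=-\int_{-\infty}^xW\phi_*'=\rho_*(x)$. Thus $\int Wk^2\le\int k'^2$, with equality only if $k'$ is a multiple of $\rho_*$. Since $H^1(-b,b)$ is compactly embedded in $L^2$, there is $\theta<1$ such that
\begin{equation}\label{gap}
\int Wk^2\le\theta\int_{-b}^bk'^2\qquad\text{whenever}\quad\int Wk=\int_{-b}^bk'=0 .
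\end{equation}

\medskip
\emph{Step 3: proof of i).} Let $\psi=\phi-\phi_0$, and let $\|\cdot\|$ be the norm of $L^2(-b,b)$. Both $\rho$ and $\rho_0$ are centred, so
$$\psi(\pm b)=\tfrac b2(n-n_0),\qquad \psi'(\pm b)=\pm\tfrac12(n-n_0).$$
Therefore $\int_{-b}^b\psi'=0$ and
\begin{equation}\label{pot}
\int\psi\,(\rho-\rho_0)\,dx=\frac b2(n-n_0)^2-\|\psi'\|^2 .
\end{equation}
In \eqref{dual} take $k=\omega_0(c-\psi)$, with the constant $c$ chosen so that $\int Wk=0$. Then $|k|\le C\|\psi'\|\le C\eta_0$. Integrating by parts and using \eqref{gap}, we get
$$\cB\ge\omega_0\Big(1-\frac\theta2-o(1)\Big)\|\psi'\|^2-C|n-n_0|\,\|\psi'\|,$$
where $o(1)$ tends to $0$ with $\eps$ and $\eta_0$. As $1-\theta/2>1/2$, there is $\theta'<1$ such that
$$\frac{\omega_0}2\|\psi'\|^2\le\theta'\cB+C(n-n_0)^2 .$$
With \eqref{pot} this gives $D^2\ge(1-\theta')\cB$ for $C_0$ large. The upper bound follows from \eqref{pot} and Step 1.

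\medskip
\emph{Step 4: the equation for $D$.} Write $\nabla^\perp=(\pa_v,-\pa_x)$. The static characteristic field is $\eps^{-1/2}\nabla^\perp h_0$, and it is also given by \eqref{slowfast} with remainder $R_0$. Hence
\begin{equation}\label{split}
(\dot x,\dot v)=\frac\omega{\omega_0\sqrt\eps}\nabla^\perp(h_0+\omega_0\psi)+\tilde R,\qquad \tilde R=R-\frac\omega{\omega_0}R_0 .
\end{equation}
By Lemma \ref{lem1}, $\nabla h_0$ is bounded on $\BB$, the field $\tilde R$ is divergence free, and $|\tilde R|\le C(s+\sqrt\eps D)$ on $\BB$. The Casimir $\int\mathcal C(G,L)$ and the number $n$ are conserved, so
$$\frac d{dt}D^2=\int G\,(\dot x,\dot v)\cdot\nabla(h_0+\omega_0\psi)=\int G\,\tilde R\cdot\nabla(h_0+\omega_0\psi).$$
Moreover $\int G_0\tilde R\cdot\nabla h_0=-\int\chi\,\tilde R\cdot\nabla\Phi(h_0)=0$, and $|\psi'|\le\|G-G_0\|_{L^1}$. The right hand side is therefore bounded by $C\|G-G_0\|_{L^1}\sup|\tilde R|$. This proves the second inequality in \eqref{diffineq}.

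\medskip
\emph{Step 5: the equations for $u_\pm$.} We have
\begin{equation}\label{neq}
\begin{gathered}
-\pa_Z\cH(Z,0,n)=\frac\lambda2\big(n_{eq}(Z)-n\big),\qquad n_{eq}(Z)=\frac{2Z^2}{\sqrt{1+\kappa Z^2}\,(3+\kappa Z^2)},\\
\frac{Z}{n_{eq}}\frac{dn_{eq}}{dZ}=\frac{6+3\kappa Z^2-\kappa^2Z^4}{(1+\kappa Z^2)(3+\kappa Z^2)} .
\end{gathered}
\end{equation}
Thus $(1,0,n_*)$ is an equilibrium, and the linearized Hamiltonian field there is
$$\big(P/\gamma_*,\ \gamma_*\sigma^2(Z-1-\beta(n-n_*))\big).$$
The static solution satisfies \eqref{slowfast} with $\dot Z=\dot P=0$ and $S_0=O(\eps)$. Since $Z_0=1+O(\eps)$, it follows that $n_0=n_*+O(\eps)$. Subtracting the static equation from \eqref{slowfast} gives
\begin{equation}\label{slow}
|\dot u_\pm\mp\sigma u_\pm|\le C\big(s^2+\eps s+|S-S_0|\big).
\end{equation}
This bound holds near the saddle whenever Lemma \ref{lem1} applies. With \eqref{lip} and $s\le\sqrt\eps$, it gives the first inequality in \eqref{diffineq}. \qed

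\section{Collapse and dispersal: proof of Theorem \ref{thm3}}

Let $V(Z)=\cH(Z,0,n_*)$ and $V_*=V(1)=\gamma_*(2+\kappa)/(3+\kappa)$. We first describe the two unstable branches of the saddle, which lie in $\{\cH=V_*\}$.

Since $\kappa<\kappa_2$, \eqref{neq} shows that $n_{eq}$ increases on $(0,1]$. So $V<V_*$ on $(0,1)$. Along the branch which starts with $u_+<0$, $P$ therefore stays negative and $Z$ takes every value in $(0,1)$.

On $(1,\infty)$, the function $V$ first decreases, has at most one critical point, and tends to $\sqrt\kappa$. The inequality $V_*>\sqrt\kappa$ is equivalent to $\kappa^2+\kappa<4$, that is, to $\kappa<\kappa_1$. In this case, along the other branch,
$$Z\to\infty,\qquad P\to P_\infty=\sqrt{V_*^2-\kappa}>0 .$$

If $u_+(0)<0$ we set $Z_1=M_*\le4/9$. If $u_+(0)>0$, then $Z_1$ is a large number, depending only on $\kappa$, which is chosen in subsection \ref{disp}. We let $\cK$ be a compact neighbourhood of the relevant branch between $Z=1$ and $Z=Z_1$. In the next subsection, constants may depend on $K$ and $\cK$.

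\subsection{The shell follows the unstable branch}

\emph{Step 1: up to $|u_+|=\eps^{3/4}$.} Consider the maximal time interval on which $G$ is supported in $\BB\cap\{h_0\le2\}$ and
$$\|G-G_0\|_{L^1}\le\eta_0,\qquad |u_+|\le\eps^{3/4},\qquad s\le2K|u_+|,\qquad D\le\eps^{-1/4}|u_+| .$$
On it, \eqref{diffineq} gives $|\dot u_\pm\mp\sigma u_\pm|\le C\sqrt\eps|u_+|$. This is the stated growth rate. It implies that $|u_+|$ increases and that $\int_0^t|u_+|\le C|u_+(t)|$. Integrating the other two inequalities in \eqref{diffineq}, we obtain
$$s\le(K+C\sqrt\eps)|u_+|,\qquad \|G-G_0\|_{L^1}\le CD\le C|u_+| .$$
By \eqref{split}, along a characteristic in the support,
$$\Big|\frac d{dt}h_0\Big|\le C\Big(\frac D{\sqrt\eps}+s\Big)\le\frac C{\sqrt\eps}|u_+| .$$
So $h_0$ changes by at most $C\eps^{1/4}$, whatever the length of the interval. All the assumed bounds except $|u_+|\le\eps^{3/4}$ have now been improved. By Lemma \ref{lem1} and Proposition \ref{prop1}, the solution exists up to $t_1$.

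\medskip
From now on the support may leave $\BB$. We consider the maximal interval starting at $t_1$ on which $Z$ has not yet passed $Z_1$ and
\begin{equation}\label{boot}
(Z,P)\in\cK,\qquad 1+\cE\le\eps^{-1/10},\qquad \eps Q\le\eps^{1/4}\ \text{ on the support of }G .
\end{equation}
Lemma \ref{lem1} applies on this interval with $w=\eps^{1/8}$, and gives
\begin{equation}\label{Sbound}
|S|\le C\big(\eps^{2/5}|P|+\eps^{9/10}\big).
\end{equation}

\medskip
\emph{Step 2: the mean motion.} Let $\eta>0$ be small and independent of $\eps$. As long as $\eps^{3/4}\le|u_+|\le\eta$ and $s\le4K|u_+|$, the bounds \eqref{slow}, \eqref{Sbound} and $S_0=O(\eps)$ give
$$|\dot u_\pm\mp\sigma u_\pm|\le C(\eta+\eps^{3/20})|u_+| .$$
As in Step 1, $|u_+|$ grows at a rate at least $\sigma/2$, and $s\le3K|u_+|$. So this stage lasts at most $C\log(1/\eps)$, and $\int|P|\,dt\le C$ during it.

Also $|\frac d{dt}\cH|\le C|S|\le C\eps^{2/5}$. Hence $\cH=V_*+o(1)$ and $n=n_*+o(1)$ as $\eps\to0$. Near the saddle, the set $\{\cH(\cdot,\cdot,n_*)=V_*\}$ is the union of the stable and unstable manifolds. The condition $s\le3K|u_+|$ excludes the stable one if $\eta$ is small. When $|u_+|=\eta$, the point $(Z,P)$ is therefore within $o(1)$ of a fixed point of the unstable branch selected by the sign of $u_+$.

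From that point, the Hamiltonian flow crosses $Z=Z_1$ transversally in a time independent of $\eps$. Since $S=o(1)$, the true motion follows it up to an error $o(1)$. We conclude that, on the interval defined by \eqref{boot}, $(Z,P)$ stays in the interior of $\cK$ and
\begin{equation}\label{integrals}
t-t_1\le C\log(1/\eps),\qquad \int_{t_1}^t(|P|+w)\le C .
\end{equation}

\medskip
\emph{Step 3: the shell stays thin.} Since $\rho$ is centred,
$$\tfrac n2|x|\le\phi(x)\le\tfrac12(n|x|+\cE).$$
The internal energy $\mathcal I=\frac12\int(v^2+\phi)G$ is thus comparable to $\cE$. The principal part of \eqref{slowfast} conserves it, so by \eqref{rough}
$$\dot{\mathcal I}=\int G\,(\phi'R_1+vR_2)\le C(|P|+w)(1+\mathcal I).$$
By \eqref{integrals} and Gronwall's lemma, $\cE\le C$.

Next, $|\pa_t\phi|\le\frac12\int|\dot x|G\le C\eps^{-1/2}$. The energy $h=v^2/2+\phi$ of a particle in the support therefore satisfies
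$$\dot h=\pa_t\phi+\phi'R_1+vR_2\le C\eps^{-1/2}+C(|P|+w)(1+h).$$
Using \eqref{integrals} again, we get $\eps Q\le C\eps(1+h)\le C\sqrt\eps\log(1/\eps)$.

This improves \eqref{boot}. The solution thus exists up to a time $t_2=t_1+O(\log(1/\eps))$ at which $Z=Z_1$. Up to $t_2$, all the particles satisfy $|z-Z|+|p-P|=o(1)$. Moreover $|\dot Z|\le1-c$ for some $c>0$, and $N=1+O(d)$ by \eqref{nu}. For $d$ small, the curve $z_+(t)=Z(t)+d/2$ is therefore timelike and lies in the vacuum. We use it to attach the Kruskal part.

\subsection{Formation of the black hole}

Let $u_+(0)<0$. At time $t_2$ we have $Z=M_*$ and $P\le-c<0$. At the point $z_+(t_2)$,
$$r=M_*+O(d),\qquad m=M=M_*+o(1),\qquad U=\int\frac pr\,f=\frac{nP}Z+o(1)<0 .$$
By \eqref{hawking}, $U^2-\Gamma^2=2M/r-1>0$. The two future null derivatives $U\pm\Gamma$ of $r$ are therefore negative, and this sphere is trapped.

The curve $z_+$ starts in the right exterior of the Kruskal spacetime and ends in $\{r<2M\}$, so it crosses the future horizon. The Kruskal part contains this horizon from the crossing point on, together with all the earlier outgoing light rays. It therefore contains the complete future null infinity of the Schwarzschild spacetime of mass $M$. Retarded time does not decrease along future directed causal curves, and on the slice $\{t=t_2,\ z\le z_+(t_2)\}$ it exceeds its value on the horizon. This slice, which contains all the matter, thus lies inside the black hole.

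\subsection{Dispersal and geodesic completeness}\label{disp}

Let $u_+(0)>0$ and $\kappa<\kappa_1$. Put
$$\Lambda=Z_1+t-t_2,\qquad c_\infty=P_\infty/V_*\in(0,1].$$
Until $Z_1$ has been chosen, constants depend only on $\kappa$. For $\eps$ small, at time $t_2$ all the particles satisfy $|z-Z_1|\le1$ and $|p-P_\infty|\le C/Z_1$. Assume that on some interval starting at $t_2$ they satisfy
\begin{equation}\label{boot2}
P_\infty/2\le p\le2P_\infty,\qquad c_\infty\Lambda/2\le z\le2\Lambda .
\end{equation}
We solve \eqref{fields} on $z\le3\Lambda$. The fields are flat for $z\le c_\infty\Lambda/2$. As long as $|\Gamma-1|$ and $|N-1|$ are at most $1/2$, we have $r\ge z/2$, and the moments have bounded integrals in $z$. Integrating the equations one after the other gives
\begin{equation}\label{weak}
|U|\le\frac C\Lambda,\quad |m|\le C,\quad |\Gamma-1|\le\frac C\Lambda,\quad |N'|\le\frac C{\Lambda^2},\quad |N-1|\le\frac C\Lambda .
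\end{equation}
For $Z_1$ large, these bounds therefore hold on all of $z\le3\Lambda$. They imply $|\dot p|\le C\Lambda^{-2}$ on the support, so that
$$p=P_\infty+O(1/Z_1),\qquad \dot z=c_\infty+O(1/Z_1).$$
We fix $Z_1$ so large that this improves \eqref{boot2}. By Proposition \ref{prop1}, the solution exists for all $t\ge t_2$, and the particles satisfy $r\ge c_\infty\Lambda/4$. Since $f$, $p$ and $L$ are bounded, so is $\me$. The energy density $\me/(4\pi r^2)$ is thus $O(t^{-2})$.

We continue $z_+$ beyond $t_2$ as the outgoing light ray $\dot z_+=N$. It stays ahead of the matter and within $z\le2\Lambda$. Consider a future inextendible causal geodesic of the resulting spacetime. It cannot return indefinitely to the compact set $\{0\le t\le t_2,\ z\le z_+(t)\}$. So it either remains eventually in the Kruskal part or enters $\{t\ge t_2,\ z\le z_+(t)\}$.

In the first case it is a Schwarzschild geodesic along which $r$ stays above a constant larger than $2M$. It is then future complete.

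In the second case it cannot leave the region, whose outer boundary is an outgoing light ray. Away from the flat centre it follows the characteristic equations of \eqref{vlasov}, with its own rest mass and angular momentum. By \eqref{hawking} and \eqref{weak},
$$|\dot e|=\Big|N'p+\frac{NUL}{r^3e}\Big|\le\Big(|N'|+\frac{N|U|}r\Big)e\le\frac C{\Lambda^2}\,e ,$$
where we used that $U=0$ for $z\le c_\infty\Lambda/2$. Hence $e$ is bounded, and the affine length $\int^\infty N\,dt/e$ is infinite.

The spacetime is thus future causally geodesically complete. In particular it is the whole maximal future development. This completes the proof of Theorem \ref{thm3}. \qed

\end{document}
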